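\documentclass{article}
\usepackage{amsthm,amsmath,amsfonts,amssymb,hyperref}
\usepackage[margin=2.2cm]{geometry}

\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\renewcommand{\div}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cU}{\mathcal{U}}

\title{Derivation of a gluey contact law for heavy rigid bodies in a viscous incompressible fluid with the no-slip boundary conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

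\begin{abstract}
We study finitely many smooth rigid bodies moving in a three-dimensional container filled with a Navier--Stokes fluid that adheres to all the boundaries. We let the density of the bodies tend to infinity and we identify the contact law that the fluid leaves behind. Along subsequences, the trajectories converge, through the collisions, to solutions of an explicit finite-dimensional system. Impacts are completely inelastic. Each contact stores the impulse that it receives, does not open before this impulse is spent, and resists sliding and rolling in proportion to it. The result holds for weak solutions with arbitrary data and shapes, until the limit configuration jams or has a degenerate contact. It justifies and extends the gluey particle model of Maury, which had been derived from a scalar differential equation.
\end{abstract}

\tableofcontents

\section{Introduction}

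Weak solutions for the motion of rigid bodies in a viscous incompressible fluid have been available for more than twenty years \cite{DE,Feireisl}. Their behavior near contact is less well understood. With the no-slip condition, a disk or a ball cannot reach a flat wall in finite time \cite{H07,HT09}. The same holds for collisions between spheres in $\R^3$ \cite{HS} and for an ellipse in a channel \cite{BHPS}. Contacts are recovered by changing the model: one can take a rough body \cite{GVH}, the Navier slip conditions \cite{GVHW}, or the Tresca conditions and a heavy body, as Hillairet and Takahashi do in \cite{HT}. A survey is given in \cite{Oschmann}.

Even without slip, a heavy particle seems to collide. Lubrication theory predicts that it stops at a distance from the wall which is exponentially small with respect to its mass \cite{DSH}. This raises the question of \emph{which contact law the Navier--Stokes equations select for heavy bodies}. Maury \cite{Maury} answered it for the scalar lubrication equation $\ddot h=-\eps\dot h/h+f$. As $\eps\to0$, he obtained the \emph{gluey particle model}, in which the particle sticks to the wall and remembers how hard it has been pressed. Lefebvre \cite{Lefebvre} proposed a version of this model for many spheres, together with a numerical scheme, and a macroscopic version is studied in \cite{PW}. Whether a body can rebound without contact is investigated in \cite{GSST}, where the proofs also concern a reduced model. In all these works the fluid is replaced from the start by a drag force. To our knowledge, no such contact law has been derived from the Navier--Stokes equations, even for one ball moving vertically. We give this derivation for any number of smooth bodies, free to translate and rotate. It shows that friction terms have to be added to the gluey model.

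\medskip

Let us set up the problem. The container $\Omega\subset\R^3$ is a bounded domain of class $C^\infty$, and we write $B_0=\R^3\setminus\Omega$. A configuration $q=(c_i,R_i)_{1\leq i\leq N}\in(\R^3\times SO(3))^N$ places the bodies at $B_i=c_i+R_i\mathsf B_i$, where $\mathsf B_i$ is the closure of a bounded $C^\infty$ domain with barycenter $0$. We call $B_0,\dots,B_N$ the \emph{objects}. A configuration is \emph{admissible} if the objects have disjoint interiors. We then denote by $\Omega_q=\R^3\setminus\bigcup_kB_k$ the fluid domain and by $\delta(q)$ the smallest distance between two objects.

To $\xi=(\ell_i,\omega_i)_{1\leq i\leq N}\in\R^{6N}$ we associate the rigid fields $\xi_i(x)=\ell_i+\omega_i\times(x-c_i)$ and $\xi_0=0$. The notation $\dot q=\xi$ means that $\dot c_i=\ell_i$ and $\dot R_i=\omega_i\times R_i$, and $\partial_\xi$ is the derivative in $q$ along this motion. The fluid has density $1$ and viscosity $\nu>0$. The body $B_i$ has density $\rho_i/\eps$, with $\rho_i>0$ fixed and $\eps\in(0,1]$. Given $T>0$ and an acceleration field $g\in L^\infty((0,T)\times\Omega)$, gravity for instance, we define a symmetric matrix $M$ and a vector $F$ by
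\[
M(q)\xi\cdot\xi=\sum_{i=1}^N\rho_i\int_{B_i}|\xi_i|^2\,dx,\qquad
F(t,q)\cdot\xi=\sum_{i=1}^N\rho_i\int_{B_i}g\cdot\xi_i\,dx .
\]
Both are Lipschitz in $q$, uniformly in $t$. The equations of motion are
\begin{equation}\label{NS}
\left\{
\begin{aligned}
&\partial_tu+u\cdot\nabla u-\nu\Delta u+\nabla p=g,\qquad \div u=0&&\text{in }\Omega_q,\\
&u=v_k&&\text{on }\partial B_k,\ 0\leq k\leq N,\\
&\dot q=v,\qquad \frac{d}{dt}\big(M(q)v\big)\cdot\xi=F\cdot\xi-\eps\sum_{i=1}^N\int_{\partial B_i}\Sigma(u,p)\mathsf n\cdot\xi_i\,d\sigma&&\text{for all }\xi\in\R^{6N}.
\end{aligned}
\right.
\end{equation}
Here $\Sigma(u,p)=2\nu D(u)-pI$, $D(u)$ is the symmetric gradient and $\mathsf n$ points out of the fluid. Letting $\eps\to0$ amounts to keeping the bodies fixed while the density and the viscosity of the fluid vanish at the same rate.

The initial data do not depend on $\eps$. They consist of an admissible $q^0$ with $\delta(q^0)>0$ and of a divergence-free $u^0\in L^2(\Omega)$, tangent to $\partial\Omega$ and equal to rigid fields $v^0_i$ in the bodies. For admissible $q$ we set
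\[
V(q)=\big\{u\in H^1_0(\Omega)\ ;\ \div u=0,\ \exists\, v\in\R^{6N},\ u=v_i\text{ in }B_i\text{ for all }i\big\},
\]
and we let $\rho^\eps$ be equal to $1$ in $\Omega_q$ and to $\rho_i/\eps$ in $B_i$. A \emph{weak solution} on $[0,T^\eps)$ is a pair $(u,q)$ with these initial data and the following properties. The path $q$ is Lipschitz and admissible, with $\delta(q)>0$. The field $u$ is weakly continuous in $L^2(\Omega)$ and belongs to $L^2(0,T^\eps;H^1_0(\Omega))$. For almost every time, $u\in V(q)$ and its rigid velocities are $v=\dot q$. For all $0\leq s\leq t<T^\eps$ and all Lipschitz fields $\phi$ on $[s,t]\times\Omega$ such that $\phi(\tau)\in V(q(\tau))$,
\begin{equation}\label{weak}
\Big[\int_\Omega\rho^\eps u\cdot\phi\,dx\Big]_s^t=\int_s^t\!\!\int_\Omega\rho^\eps u\cdot(\partial_t\phi+u\cdot\nabla\phi)-2\nu D(u):D(\phi)+\rho^\eps g\cdot\phi\,dx\,d\tau .
\end{equation}
Finally, for all $t<T^\eps$,
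\begin{equation}\label{nrj}
\Big[\frac12\int_\Omega\rho^\eps|u|^2\,dx\Big]_0^t+2\nu\int_0^t\!\!\int_\Omega|D(u)|^2\,dx\,d\tau\leq\int_0^t\!\!\int_\Omega\rho^\eps g\cdot u\,dx\,d\tau .
\end{equation}
We recall the existence result of \cite{DE,Feireisl}. Before contact, their test functions may be replaced by Lipschitz ones by density.

\begin{Theorem}\label{thm_old}
For every $\eps\in(0,1]$ there is a weak solution $(u^\eps,q^\eps)$ on an interval $[0,T^\eps)$ such that either $T^\eps=T$, or $T^\eps<T$ and $\delta(q^\eps(t))\to0$ as $t\to T^\eps$.
\end{Theorem}

We turn to the coefficients of the limit system. A \emph{contact} of an admissible configuration is a point $x$ that belongs to two objects $B_i$, $B_j$, with $i<j$. We use orthonormal coordinates $(y,z)\in\R^2\times\R$ centered at $x$, the $z$-axis being directed by the normal $n$ that points into $B_j$. Near $x$,
\begin{equation}\label{graphs}
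B_j=\{z\geq\varphi_+(y)\},\qquad B_i=\{z\leq-h-\varphi_-(y)\},\qquad \varphi_\pm(y)=O(|y|^2),
\end{equation}
with $h=0$. We set $\gamma=\varphi_++\varphi_-$ and $K=\nabla^2\gamma(0)$. The contact is \emph{nondegenerate} if $K$ is positive definite. In this case, for all nearby configurations, the signed distance to $B_i$ has exactly one critical point on $\partial B_j$ near $x$, and it is a nondegenerate minimum. We still call this point $x$ and we call $h$ the minimal value. Then \eqref{graphs} persists, all its ingredients are smooth in $q$, and
\[
G\cdot\xi:=n\cdot(\xi_j-\xi_i)(x)=\partial_\xi h .
\]
Given $\xi$, let $V_\xi(y)\in\R^2$ and $W_\xi(y)\in\R$ be the $y$ and $z$ components of $\xi_j-\xi_i$ at the point $(y,\varphi_+(y))$. We set
\begin{equation}\label{deff}
f_\xi=W_\xi-V_\xi\cdot\nabla\varphi_++\tfrac12\div(\gamma V_\xi),\qquad\text{so that }f_\xi(0)=G\cdot\xi .
\end{equation}
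There is a unique affine function $P_\xi$ such that
\begin{equation}\label{defP}
\nabla P_\xi\cdot\nabla\gamma+2P_\xi\Delta\gamma=-12f_\xi+O(|y|^2).
\end{equation}
It is given by $P_\xi(0)=-6\,G\cdot\xi/\tr K$ and $(K+2(\tr K)I)\nabla P_\xi=-12\nabla f_\xi(0)-2P_\xi(0)\nabla\Delta\gamma(0)$. With the notation
\[
L(\psi)=\tfrac12\tr\big(K^{-1}\nabla^2\psi(0)\big)-\tfrac12K^{-1}\nabla\psi(0)\cdot\nabla\big[\tr(K^{-1}\nabla^2\gamma)\big](0),
\]
we define a number $k$ and two bilinear forms on $\R^{6N}$:
\begin{equation}\label{coef}
\begin{gathered}
k=\frac{12\pi}{\tr K\sqrt{\det K}},\qquad
\cB(v,\xi)=\frac{\tr K}{6}\Big[V_v(0)\cdot V_\xi(0)-L(P_\xi f_v)\Big],\\
\cA(v,\xi)=\cB(v,\xi)+\frac1k\,\partial_v(kG)\cdot\xi .
\end{gathered}
\end{equation}

An admissible configuration is \emph{regular} if its contacts are nondegenerate, hence finitely many, and if it is not jammed: some $\xi$ satisfies $G_x\cdot\xi>0$ for all its contacts $x$. This is an open condition. A \emph{gluey motion} is a locally Lipschitz pair $(q,U)$, with $q(t)$ regular and $U(t)\in\R^{6N}$, such that for almost every $t$ there are numbers $\mu_x\geq0$, indexed by the contacts $x$ of $q(t)$, for which
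\begin{equation}\label{gluey}
\dot q=v,\qquad M(q)v=U+\sum_x\mu_xG_x,\qquad \dot U=F-\sum_x\mu_x\,\cA_x(v,\cdot).
\end{equation}
The initial conditions are always $q(0)=q^0$ and $U(0)=M(q^0)v^0$. Our main result is the following.

\begin{Theorem}\label{main}
Let $(u^\eps,q^\eps)$ be weak solutions as in Theorem \ref{thm_old} and let $v^\eps=\dot q^\eps$. From any sequence $\eps\to0$ one can extract a subsequence for which there are $T_*\in(0,T]$ and a gluey motion $(q,U)$ on $[0,T_*)$ with the following properties.
\begin{itemize}
\item For every $T'<T_*$, we have $T^\eps>T'$ for small $\eps$, and
\[
q^\eps\to q\ \text{ uniformly on }[0,T'],\qquad v^\eps\to v\ \text{ strongly in }L^2(0,T').
\]
\item Locally in time, the multiplier $\mu$ of a contact is the weak-$*$ limit in $L^\infty$ of $\nu\eps\,k(q^\eps)\ln(1/h(q^\eps))$.
\item Either $T_*=T$, or $q(t)$ tends to a configuration that is not regular as $t\to T_*$.
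\end{itemize}
\end{Theorem}

The system \eqref{gluey} needs no additional impact law, since it already contains one.

\begin{Proposition}\label{prop_limit}
Let $(q,U)$ be a gluey motion on $[0,T']$.
\begin{enumerate}
\item At every $t_0<T'$, the path $q$ has a right derivative $v^+$. It is the projection of $M^{-1}U(t_0)$, for the scalar product defined by $M=M(q(t_0))$, on the cone
\[
\{\xi\ ;\ G_x\cdot\xi\geq0\text{ for all contacts $x$ of }q(t_0)\}.
\]
If there is no contact just before $t_0>0$, then $M^{-1}U(t_0)$ is the incoming velocity.
\item If $q(t)$ has at most one contact for each $t$, then $(q,U)$ is the only gluey motion on $[0,T']$. If moreover $T'<T$, the whole family $q^\eps$ converges to $q$ on $[0,T']$.
\end{enumerate}
\end{Proposition}

Thus bodies in free flight collide according to the completely inelastic law of Moreau \cite{Moreau}, even when several contacts form at once. In particular, a body that hits a wall at one point does not rebound.

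Let us make the model explicit for balls. Consider a contact between balls of radii $a_i$ and $a_j$, where $a_i=\infty$ stands for a flat wall and $a_i=-R$ for a spherical container of radius $R$. Set
\[
\frac1a=\frac1{a_i}+\frac1{a_j},\qquad s_\xi=V_\xi(0),\qquad b_\xi=n\times(\omega_j-\omega_i)+\frac12\Big(\frac1{a_i}-\frac1{a_j}\Big)s_\xi ,
\]
with $\omega_0=0$. Then $\gamma=|y|^2/(2a)+O(|y|^4)$, $f_\xi=G\cdot\xi+b_\xi\cdot y+O(|y|^3)$ and $P_\xi=-3a\,G\cdot\xi-\frac{12a}5b_\xi\cdot y$. During contact $G\cdot v=0$, so that
\begin{equation}\label{balls}
k=6\pi a^2,\qquad \cB(v,\xi)=\frac1{3a}\,s_v\cdot s_\xi+\frac{4a}5\,b_v\cdot b_\xi .
\end{equation}
Formally, \eqref{gluey} becomes $M\dot v=F+\sum\dot\mu_xG_x-\sum\mu_x\cB_x(v,\cdot)$. So $\mu_x$ is the normal impulse accumulated by the contact, and $-\mu_x$ plays the role of the adhesion potential of \cite{Maury,Lefebvre}. The last term is a sliding and rolling friction, which these models do not contain.

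For instance, take one ball of mass $m/\eps$ near a flat wall, with $g$ independent of $x$. Let $Y(t)$ be the signed gap of the free motion that ignores both the fluid and the wall. The normal component of \eqref{gluey} is a Skorokhod problem, whose solution is
\[
h(t)=Y(t)+\max_{s\leq t}\,(-Y(s))_+,\qquad \mu=m(\dot h-\dot Y).
\]
If $g=0$ and the normal impact speed is $\lambda$, the ball stays on the wall with $\mu=m\lambda$. By \eqref{balls}, its sliding and its rolling then decay exponentially, at rates proportional to $\lambda$.

In some natural situations all the admissible configurations are regular, so that $T_*=T$. This is so for one convex body in a convex container whose principal curvatures are all smaller than those of the body. Indeed, there is at most one contact by Blaschke's rolling theorem, and the whole family converges. It is also so for $N$ balls in $\Omega=B(0,R)$ with $\sum a_i<R$. Each connected cluster then lies in some ball $\overline B(x_0,\sum a_i)$, so its contacts $x$ with $\partial\Omega$ satisfy $x\cdot x_0>0$. The velocities $\ell_i=c_i-\lambda x_0$, with $\lambda$ large, open all the contacts of this cluster.

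We do not describe the motion after a jam or a degenerate contact. We do not claim uniqueness for \eqref{gluey} when several contacts coexist, and we do not study the limit of the fluid velocity.

\medskip

The proof of Theorem \ref{main} rests on the method used in \cite{HT} to produce contacts for a heavy disk, which goes back to \cite{H07,HT09}. One inserts in the weak formulation a field built from a cubic profile across the gap. The free coefficients of this profile and a pressure are adjusted so that the singular terms cancel. The drag then becomes a time derivative, and the inertial terms are bounded by the dissipation, with constants independent of the gap. In \cite{HT} this gives one inequality for one vertical motion. Here we need an identity for all $6N$ degrees of freedom, and this raises two difficulties.

First, the gaps are of size $e^{-C/\eps}$, so the logarithmic part of the drag survives in the limit and has to be computed exactly. For the Stokes system, such expansions are classical at the formal level \cite{OS,Cox,CB}, and the lubrication approximation is justified in \cite{HK}. We give a direct construction, which also provides the bounds needed for the evolution problem.

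Second, an impact dissipates a finite fraction of the energy of the bodies. Bounding the convective term by the dissipation therefore leaves an error as large as the main terms. We make this error small with the logarithmic cut-off of Hopf \cite{Hopf}. As a result, we never have to prove that the energy of the fluid is small.

The paper is organized as follows. In Section \ref{sec2} we prove a Hardy inequality, we state an approximate momentum balance, and we deduce Theorem \ref{main} from it. We also prove Proposition \ref{prop_limit}. In Section \ref{sec3} we construct the test functions and we establish the momentum balance.

\section{Main steps in the proof of Theorem \ref{main}}\label{sec2}

From now on, $C$ and the constants implied by $O(\cdot)$ do not depend on $\eps$ or on the size of the gaps. We write $\|\cdot\|_r$ for the norm of $L^r(\Omega)$. If $u\in V(q)$ has rigid velocities $v$, then
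\begin{equation}\label{korn}
2\|D(u)\|_2^2=\|\nabla u\|_2^2,\qquad |v|+\|u\|_6\leq C\|\nabla u\|_2 .
\end{equation}
We multiply \eqref{nrj} by $\eps$ and we use that $\eps\rho^\eps$ is bounded. Gr\"onwall's lemma gives
\begin{equation}\label{bounds}
\sup_{[0,T^\eps)}\big(|v^\eps|^2+\eps\|u^\eps\|_2^2\big)+\eps\int_0^{T^\eps}\|\nabla u^\eps\|_2^2\,dt\leq C .
\end{equation}

\subsection{An adapted Hardy inequality}

The velocity of the bodies is bounded, whereas $\nabla u^\eps$ may be of order $\eps^{-1/2}$. The next lemma separates these two contributions to $u^\eps$. We set $d_k(x)=\operatorname{dist}(x,B_k)$ and $d=\min_{0\leq k\leq N}d_k$.

\begin{Lemma}\label{hardy}
Let $q$ be admissible and let $u\in V(q)$ have rigid velocities $v$. There is a function $e_u\geq0$ such that
\[
|u|\leq C|v|+d\,e_u\quad\text{in }\Omega_q,\qquad \|e_u\|_{L^2(\Omega_q)}\leq C\|\nabla u\|_2 .
\]
\end{Lemma}

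\begin{proof}
We extend $u$ by zero outside $\Omega$. The field $u-v_k$ vanishes on $B_k$. We apply Hardy's inequality outside this one object, in a large ball containing $\Omega$, regardless of the other objects. Together with \eqref{korn}, it yields
\[
\|(u-v_k)/d_k\|_{L^2(\Omega_q)}\leq C(\|u\|_{H^1}+|v|)\leq C\|\nabla u\|_2 .
\]
The constant does not depend on $q$, since $B_k$ is a displacement of a fixed smooth set. It suffices to take $e_u=\sum_k|u-v_k|/d_k$.
\end{proof}

\subsection{Final step of the proof of Theorem \ref{main}}

Let $q_*$ be a regular configuration, and let us label its contacts by an index $\alpha$. On a small neighborhood $\cU$ of $q_*$, the quantities $h_\alpha$, $G_\alpha$, $k_\alpha$, $\cA_\alpha$ are smooth with bounded derivatives, and $h_\alpha\leq1/3$. Moreover, there are $c>0$ and $\xi_*\in\R^{6N}$ such that, for all admissible $q\in\cU$ and all $\alpha$,
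\begin{equation}\label{chart}
\min\big(c,\min_\beta h_\beta(q)\big)\leq\delta(q)\leq h_\alpha(q),\qquad G_\alpha(q)\cdot\xi_*\geq1 .
\end{equation}
The contacts of such a $q$ correspond to the indices for which $h_\alpha(q)=0$. As long as $q^\eps\in\cU$, we set
\begin{equation}\label{defmu}
\mu^\eps_\alpha=\nu\eps\,k_\alpha(q^\eps)\ln\frac1{h_\alpha(q^\eps)}\geq0,\qquad
U^\eps=M(q^\eps)v^\eps-\sum_\alpha\mu_\alpha^\eps G_\alpha(q^\eps).
\end{equation}
The main ingredient is the following momentum balance, which is proved in Section \ref{sec3}.

\begin{Lemma}\label{lem_ode}
If $\cU$ is small enough, there is a function $\kappa(\eps)$, tending to $0$ with $\eps$, such that the following holds. Whenever $t<T^\eps$ and $q^\eps([s,t])\subset\cU$,
\begin{gather}
\Big|U^\eps(t)-U^\eps(s)-\int_s^t\Big(F(\tau,q^\eps)-\sum_\alpha\mu^\eps_\alpha\,\cA_\alpha(q^\eps)(v^\eps,\cdot)\Big)d\tau\Big|\leq\kappa(\eps),\label{ode1}\\
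\sum_\alpha\int_s^t\mu_\alpha^\eps\,|G_\alpha(q^\eps)\cdot v^\eps|\,d\tau\leq C\sqrt\eps .\label{ode2}
\end{gather}
\end{Lemma}

\begin{proof}[Proof of Theorem \ref{main}]
We extend $q^\eps$ by a constant after $T^\eps$. By \eqref{bounds}, these paths are uniformly Lipschitz. Along a subsequence, $q^\eps\to q$ uniformly on $[0,T]$, and $v^\eps\rightharpoonup v=\dot q$ weakly-$*$ in $L^\infty$. The limit is admissible. Let $T_*$ be the first time at which $q$ is not regular, or $T_*=T$ if there is none. Then $T_*>0$ and the last assertion of the theorem holds.

Fix $T'<T_*$. By compactness, there are times $0=t_0<\dots<t_J=T'$ such that each set $q([t_l,t_{l+1}])$ lies in an open set $\cU_l$ given by Lemma \ref{lem_ode}. For small $\eps$, the same is true of $q^\eps([t_l,t_{l+1}])$.

\medskip
\noindent{\bf Bound on the multipliers.} We show by induction on $l$ that
\begin{equation}\label{ind}
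T^\eps>t_l\quad\text{and}\quad\delta(q^\eps(t_l))\geq e^{-C/\eps}\qquad\text{for small }\eps .
\end{equation}
This is clear for $l=0$. Assume it for some $l<J$, and work in $\cU_l$. By \eqref{chart}, $\mu^\eps_\alpha(t_l)$ and $U^\eps(t_l)$ are bounded. For $t\in[t_l,t_{l+1}]$ with $t<T^\eps$, we take the scalar product of the second relation in \eqref{defmu} with $\xi_*$, and then we use \eqref{ode1}:
\[
\sum_\alpha\mu_\alpha^\eps(t)\leq C\big(1+|U^\eps(t)|\big)\leq C+C\int_{t_l}^t\sum_\alpha\mu^\eps_\alpha\,d\tau .
\]
By Gr\"onwall's lemma, the $\mu_\alpha^\eps$ are bounded. Hence $\delta(q^\eps(t))\geq e^{-C/\eps}$ by \eqref{chart}. The alternative of Theorem \ref{thm_old} then gives \eqref{ind} at rank $l+1$.

\medskip
\noindent{\bf Weak limits.} We work on one interval $I=[t_l,t_{l+1}]$. By \eqref{ode1}, $U^\eps$ is within $\kappa(\eps)$ of a bounded family of uniformly Lipschitz functions. After a new extraction, $U^\eps$ converges uniformly to a Lipschitz function $U$, and $\mu^\eps_\alpha\rightharpoonup\mu_\alpha\geq0$ weakly-$*$ in $L^\infty(I)$. Since $\mu_\alpha^\eps h_\alpha(q^\eps)=O(\eps)$, we obtain
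\begin{equation}\label{lim1}
M(q)v=U+\sum_\alpha\mu_\alpha G_\alpha(q),\qquad \mu_\alpha h_\alpha(q)=0\qquad\text{a.e. in }I .
\end{equation}
The derivative $G_\alpha\cdot v$ of the Lipschitz function $h_\alpha(q)$ vanishes almost everywhere on the set where this function is zero. Therefore $\mu_\alpha\,G_\alpha\cdot v=0$ almost everywhere.

\medskip
\noindent{\bf Strong convergence of the velocities.} Using \eqref{defmu}, \eqref{ode2} and then \eqref{lim1}, we find
\[
\int_IM(q^\eps)v^\eps\cdot v^\eps\,dt=\int_IU^\eps\cdot v^\eps\,dt+O(\sqrt\eps)\longrightarrow\int_IU\cdot v\,dt=\int_IM(q)v\cdot v\,dt .
\]
Hence $v^\eps\to v$ strongly in $L^2(I)$. We can now pass to the limit in the products $\mu^\eps_\alpha v^\eps$ of \eqref{ode1}, and this gives the equation on $U$ in \eqref{gluey}.

\medskip
\noindent{\bf Matching.} For $0<l<J$, the contacts of $q(t_l)$ are listed both in $\cU_{l-1}$ and in $\cU_l$, and they define the same functions near $q(t_l)$. The other indices satisfy $h_\alpha(q(t_l))>0$, so that $\mu_\alpha^\eps(t_l)=O(\eps)$. Thus the two definitions of $U^\eps(t_l)$ differ by $O(\eps)$, and $U$ is continuous at $t_l$. For the same reason, $U(0)=M(q^0)v^0$. A diagonal extraction as $T'\to T_*$ completes the proof.
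\end{proof}

\subsection{Properties of the limit system}

\begin{proof}[Proof of Proposition \ref{prop_limit}]
1. We use the neighborhood $\cU$ of $q_*=q(t_0)$, and a superscript $*$ denotes values at $t_0$. We set $\mu_\alpha=0$ when $h_\alpha>0$. By \eqref{chart}, the multipliers are bounded near $t_0$. The projection $v^+$ is characterized by
\[
M^*v^+=U^*+\sum_\alpha\mu_\alpha^+G^*_\alpha,\qquad \mu^+_\alpha\geq0,\qquad G_\alpha^*\cdot v^+\geq0,\qquad\mu_\alpha^+\,G_\alpha^*\cdot v^+=0 .
\]
Let $\tau=t-t_0>0$ and $X(t)=\int_{t_0}^t(v-v^+)$, so that $X=O(\tau)$. Then
\[
G_\alpha^*\cdot X=h_\alpha(q(t))-\tau\,G_\alpha^*\cdot v^++O(\tau^2).
\]
It follows that $\mu_\alpha G^*_\alpha\cdot X\leq C\tau^2$ and $\mu_\alpha^+G_\alpha^*\cdot X\geq-C\tau^2$. Consequently,
\[
\frac12\frac d{dt}\big(M^*X\cdot X\big)=\sum_\alpha(\mu_\alpha-\mu_\alpha^+)\,G_\alpha^*\cdot X+O(\tau)|X|\leq C\tau^2 .
\]
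Hence $X=O(\tau^{3/2})$, and $v^+$ is the right derivative of $q$. Finally, $Mv=U$ on any interval without contact, and $U$ is continuous. This gives the last claim.

2. It suffices to show that a gluey motion which agrees with $(q,U)$ at a time $t_0$ agrees with it shortly afterwards. This is clear if $q(t_0)$ has no contact. Otherwise, only one gap $h$ is involved. At almost every time when $\mu>0$ we have $G\cdot v=0$, and therefore
\[
v=v_\parallel(q,U):=M^{-1}U-\frac{G\cdot M^{-1}U}{G\cdot M^{-1}G}\,M^{-1}G .
\]
Thus $X=(q,U)$ solves $\dot X=E(t,X)+\mu E_1(X)$, with
\[
E=(M^{-1}U,F),\qquad E_1=\big(M^{-1}G,-\cA(v_\parallel,\cdot)\big).
\]
The field $E_1$ is smooth, and the derivative of $h$ along it is $G\cdot M^{-1}G>0$. We can therefore choose local coordinates $(h,Z)$ such that $Z$ is constant along $E_1$. In these coordinates,
\[
\dot Z=E_Z(t,h,Z),\qquad \dot h=E_h(t,h,Z)+\hat\mu,\qquad h\geq0,\quad\hat\mu\geq0,\quad\hat\mu h=0,
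\]
where $E_Z$ and $E_h$ are Lipschitz in $(h,Z)$. Two solutions satisfy $(\hat\mu_1-\hat\mu_2)(h_1-h_2)\leq0$. Gr\"onwall's lemma applied to $|h_1-h_2|^2+|Z_1-Z_2|^2$ shows that they coincide.

As a consequence, every limit provided by Theorem \ref{main} agrees with $q$ up to time $\min(T_*,T')$. Since $q$ is regular on $[0,T']$ and $T'<T$, this forces $T_*>T'$. So the whole family converges.
\end{proof}

\section{Proof of Lemma \ref{lem_ode}}\label{sec3}

We fix a regular configuration $q_*$. We choose first $r>0$ small and then $\cU$ small, so that the following holds for $q\in\cU$. In the coordinates attached to the contact $\alpha$, let
\[
\cC_\alpha=\{|y|<2r,\ |z|<2r\}.
\]
These cylinders are pairwise disjoint. Each of them meets only the two objects of its contact, and these objects are described there by \eqref{graphs}. Moreover, $|h|+|\varphi_+|+|\varphi_-|\leq r/2$, and $\gamma(y)$ is comparable to $|y|^2$.

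In the whole section, $q\in\cU$ is admissible with $\delta(q)>0$. The gap and its thickness are
\[
\cG_\alpha=\Omega_q\cap\cC_\alpha\cap\{|y|<r\},\qquad H(y)=h+\gamma(y).
\]
We shall often use that
\begin{equation}\label{int}
\int_{|y|<2r}\frac{dy}{H^a}\leq
\begin{cases}
C&\text{if }a<1,\\
C\ln(1/h)&\text{if }a=1,\\
C/h&\text{if }a=2.
\end{cases}
\end{equation}
We denote by $\partial_q$ any first derivative with respect to the configuration.

\medskip

We begin with a single gap, between $B_i$ and $B_j$, and we drop the index $\alpha$. The vector $\xi$ is fixed. By \eqref{defP}, the smooth function
\[
e=-f_\xi-\tfrac1{12}\big(\nabla P_\xi\cdot\nabla\gamma+2P_\xi\Delta\gamma\big)
\]
is $O(|y|^2)$. We define
\begin{equation}\label{defQ}
Q_\xi=-\frac{H^3}{12}\nabla\Big(\frac{P_\xi}{H^2}\Big)+\widetilde Q_\xi,\qquad
\widetilde Q_\xi=-\frac h2\big(V_\xi-V_\xi(0)\big)+y\int_0^1t\,e(ty)\,dt .
\end{equation}
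The first term of $Q_\xi$ equals $-\frac1{12}(H\nabla P_\xi-2P_\xi\nabla\gamma)$, and its divergence is $-f_\xi-e$. The last term of $\widetilde Q_\xi$ has divergence $e$. Hence, by \eqref{deff},
\begin{equation}\label{divQ}
\div Q_\xi=-f_\xi-\frac h2\div V_\xi,\qquad \div\Big(\frac H2V_\xi+Q_\xi\Big)=-W_\xi+V_\xi\cdot\nabla\varphi_+ .
\end{equation}
Let $\zeta=(z+h+\varphi_-)/H$. This variable runs from $0$ to $1$ across the gap. In $\cC$ we define an $\R^2$-valued function by
\[
\Lambda=
\begin{cases}
0&\text{in }B_i,\\
\frac12HV_\xi\,\zeta^2+Q_\xi\,(3\zeta^2-2\zeta^3)&\text{in }\Omega_q,\\
\Lambda^+&\text{in }B_j,
\end{cases}
\qquad
\Lambda^+=\frac H2V_\xi+Q_\xi+\int_{\varphi_+}^z(\xi_j-\xi_i)_y\,dz' .
\]
The subscripts $y$ and $z$ denote components. The local field and the local pressure are
\[
w_\alpha[\xi]=\curl(\Lambda\times n)=(\partial_z\Lambda,\,-\div_y\Lambda),\qquad p_\alpha[\xi]=\frac{P_\xi}{H^2}+\partial_z(w_\alpha)_z .
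\]
Both $\Lambda$ and $\partial_z\Lambda$ are continuous across the two surfaces, hence so are all the first derivatives of $\Lambda$. Thus $w_\alpha$ is locally Lipschitz in $(q,x)$. The function $\Lambda^+$ is smooth in $(q,x)$ on the whole cylinder, with bounds that do not depend on $h$. By the second relation in \eqref{divQ},
\begin{equation}\label{Lplus}
\curl(\Lambda^+\times n)=\xi_j-\xi_i\qquad\text{in }\cC .
\end{equation}
So $w_\alpha=0$ in $B_i$ and $w_\alpha=\xi_j-\xi_i$ in $B_j$.

\begin{Lemma}\label{lem_gap}
Let $|\xi|\leq1$. In $\Omega_q\cap\cC_\alpha$, the pair $(w_\alpha,p_\alpha)=(w_\alpha[\xi],p_\alpha[\xi])$ satisfies
\begin{equation}\label{ptw}
|w_\alpha|\leq\frac C{H^{1/2}},\qquad |\nabla w_\alpha|+|\partial_qw_\alpha|+|\Delta w_\alpha-\nabla p_\alpha|\leq\frac C{H^{3/2}},\qquad |p_\alpha|\leq\frac C{H^2}.
\end{equation}
Moreover, for all $v\in\R^{6N}$,
\begin{equation}\label{resist}
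2\int_{\cG_\alpha}D(w_\alpha[v]):D(w_\alpha[\xi])\,dx
=k\Big[\frac{(G\cdot v)(G\cdot\xi)}h+\cB(v,\xi)\ln\frac1h\Big]+O\Big(|v|+|G\cdot v|\ln\frac1h\Big).
\end{equation}
\end{Lemma}

\begin{proof}
We say that a function of $(q,y,z)$ has \emph{order} $a$ if, in the fluid part of $\cC$, its derivatives $\partial_y^\beta\partial_z^m\partial_q^l$ are $O(H^{a-|\beta|/2-m-l})$. Orders add under multiplication. Since $|y|\leq CH^{1/2}$, a smooth function of $(q,y)$ that is $O(|y|^m)$ has order $m/2$. Also, $h$ has order $1$, $H^a$ has order $a$, and $\zeta$ has order $0$.

It follows that $\widetilde Q_\xi$ has order $3/2$, and that $Q_\xi-\frac16P_\xi(0)\nabla\gamma$ has order $1$. Since $P_\xi(0)$ is proportional to $G\cdot\xi$, both $Q_\xi$ and $\Lambda$ are of the form
\begin{equation}\label{orders}
(G\cdot\xi)\times(\text{a function of order }1/2)\ +\ (\text{a function of order }1,\text{ linear in }\xi).
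\end{equation}

\medskip
\noindent{\bf Pointwise bounds.} Write $w=w_\alpha$. By \eqref{orders}, $w_y$ has order $-1/2$ and $w_z$ has order $0$. This gives the bounds on $w$, $\nabla w$ and $p_\alpha$. It also gives the bound on $\partial_qw$, because the motion of the coordinates only adds $O(|w|+|\nabla w|)$. Next, $\partial_z^2w_y=-12Q_\xi/H^3$. So \eqref{defQ} yields
\[
(\Delta w-\nabla p_\alpha)_y=\Delta_yw_y-\nabla_y\partial_zw_z-\frac{12\widetilde Q_\xi}{H^3},\qquad
(\Delta w-\nabla p_\alpha)_z=\Delta_yw_z .
\]
All these terms are $O(H^{-3/2})$, and \eqref{ptw} is proved.

\medskip
\noindent{\bf Reduction to integrals in $y$.} If $\Lambda$ has order $a$, then $\partial_zw_y$ has order $a-2$, the derivatives $\nabla_yw_y$ and $\partial_zw_z$ have order $a-3/2$, and $\nabla_yw_z$ has order $a-1$. With \eqref{orders}, we deduce
\[
2D(w[v]):D(w[\xi])=\partial_zw_y[v]\cdot\partial_zw_y[\xi]+O\Big(\frac{|G\cdot v|}{H^2}+\frac{|v|}{H^{3/2}}\Big).
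\]
We have $\partial_zw_y[\xi]=V_\xi/H+6Q_\xi(1-2\zeta)/H^2$. We integrate in $z$ and we use \eqref{int}. Up to the error allowed in \eqref{resist}, the left-hand side of \eqref{resist} equals
\begin{equation}\label{reyn}
\int_{|y|<r}\frac{V_v\cdot V_\xi}H\,dy+12\int_{|y|<r}\frac{Q_v\cdot Q_\xi}{H^3}\,dy .
\end{equation}
In the second integral we insert \eqref{defQ} for $Q_\xi$. The contribution of $\widetilde Q_\xi$ is $O(|G\cdot v|\ln(1/h)+|v|)$, by \eqref{orders} and \eqref{int}. In the remaining term we integrate by parts. The boundary term on $\{|y|=r\}$ is $O(|v|)$, and \eqref{divQ} and \eqref{int} give
\begin{equation}\label{ipp}
-\int_{|y|<r}Q_v\cdot\nabla\Big(\frac{P_\xi}{H^2}\Big)dy=-\int_{|y|<r}\frac{P_\xi f_v}{H^2}\,dy+O(|v|).
\end{equation}

\medskip
\noindent{\bf Expansion of the integrals.} Let $H_0=h+t$, where $t=\frac12Ky\cdot y$. For a smooth function $\psi$, we denote by $\psi_m$ its Taylor term of degree $m$ at $0$, and similarly for $\gamma$. Then
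\[
\frac1H=\frac1{H_0}+O(H^{-1/2}),\qquad \frac1{H^2}=\frac1{H_0^2}-\frac{2\gamma_3}{H_0^3}+O(H^{-1}).
\]
It follows that
\[
\frac{\psi}{H^2}=\frac{\psi(0)+\psi_2}{H_0^2}-\frac{2\psi_1\gamma_3}{H_0^3}+(\text{terms odd in }y)+O\Big(\frac{|\psi(0)|}H+\frac{\|\psi\|_{C^3}}{H^{1/2}}\Big).
\]
The odd terms have zero integral on the disk. For the other terms we replace the disk by an ellipse $\{t<t_0\}$, which costs $O(\|\psi\|_{C^3})$. We then write $y=\sqrt{2t}\,K^{-1/2}(\cos\theta,\sin\theta)$, so that $dy=(\det K)^{-1/2}dt\,d\theta$. The means with respect to $\theta$ are
\[
\langle\psi_2\rangle=\frac t2\tr\big(K^{-1}\nabla^2\psi(0)\big),\qquad
\langle\psi_1\gamma_3\rangle=\frac{t^2}4K^{-1}\nabla\psi(0)\cdot\nabla\big[\tr(K^{-1}\nabla^2\gamma)\big](0).
\]
For $m=0,1,2$, we have $\int_0^{t_0}t^m(h+t)^{-m-1}dt=\ln(1/h)+O(1)$. Therefore
\begin{align*}
\int_{|y|<r}\frac\psi H\,dy&=\frac{2\pi}{\sqrt{\det K}}\,\psi(0)\ln\frac1h+O(\|\psi\|_{C^1}),\\
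\int_{|y|<r}\frac\psi{H^2}\,dy&=\frac{2\pi}{\sqrt{\det K}}\Big[\frac{\psi(0)}h+L(\psi)\ln\frac1h\Big]+O\Big(|\psi(0)|\ln\frac1h+\|\psi\|_{C^3}\Big).
\end{align*}
We apply the first formula to $\psi=V_v\cdot V_\xi$ in \eqref{reyn}. We apply the second one to $\psi=P_\xi f_v$ in \eqref{ipp}, where $\psi(0)=-6(G\cdot v)(G\cdot\xi)/\tr K$. In view of \eqref{coef}, this gives \eqref{resist}.
\end{proof}

We now glue the local fields together and we make the convective term small. Below, $C_\eta$ denotes constants that may also depend on the parameter $\eta$.

\begin{Proposition}\label{prop_test}
Let $\cU$ and $\eta>0$ be small enough, and let $|\xi|\leq1$. There is a field $w=w(q,x)$, locally Lipschitz in $(q,x)$, that belongs to $V(q)$ and equals $\xi_k$ in $B_k$. It satisfies $\|w\|_2\leq C_\eta$. Moreover, for all $u\in V(q)$ with rigid velocities $v$,
\begin{gather}
\Big|2\int_\Omega D(u):D(w)\,dx-\sum_\alpha k_\alpha\Big[\frac{(G_\alpha\cdot v)(G_\alpha\cdot\xi)}{h_\alpha}+\cB_\alpha(v,\xi)\ln\frac1{h_\alpha}\Big]\Big|\leq C_\eta\|\nabla u\|_2,\label{visc}\\
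\int_{\Omega_q}|u|\,|\partial_qw|\,dx\leq C_\eta\|\nabla u\|_2,\qquad
\int_{\Omega_q}|u|^2|\nabla w|\,dx\leq C\sqrt\eta\,\|\nabla u\|_2^2+C_\eta|v|^2,\label{inert}\\
\sum_\alpha|G_\alpha\cdot v|\ln\frac1{h_\alpha}\leq C\|\nabla u\|_2 .\label{normal}
\end{gather}
\end{Proposition}

\begin{proof}
We fix a smooth function $S:\R\to[0,1]$, equal to $0$ on $(-\infty,1/3]$ and to $1$ on $[2/3,\infty)$.

\medskip
\noindent{\bf A first extension.} The rigid field $\xi_k$ is the curl of
\[
A_k=\tfrac12\ell_k\times(x-c_k)-\tfrac12|x-c_k|^2\omega_k,
\]
with the convention $A_0=0$. Let $\alpha$ be a contact between $B_i$ and $B_j$. By \eqref{Lplus}, we can write $\Lambda^+\times n-A_j+A_i=\nabla\psi_\alpha$ in $\cC_\alpha$, with $\psi_\alpha$ smooth in $(q,x)$. We set
\[
\Psi_\alpha=A_i+\Lambda\times n-\nabla\big(S(\zeta)\psi_\alpha\big).
\]
Then $\Psi_\alpha=A_i$ in $B_i$, $\Psi_\alpha=A_j$ in $B_j$, and $\curl\Psi_\alpha=\xi_i+w_\alpha[\xi]$.

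Let $\sigma_\alpha(y,z)$ be a smooth cut-off, supported in $\cC_\alpha$ and equal to $1$ on $\{|y|\leq r,\ |z|\leq r\}$. For $k\geq1$, let $\theta_k$ be a smooth cut-off that moves with $B_k$ and equals $1$ near $B_k$. We take its support close to $B_k$ and we shrink $\cU$, so that this support meets the other objects only inside the sets $\{\sigma_\alpha=1\}$. We define
\[
w^0[\xi]=\curl\Big[\Big(1-\sum_\alpha\sigma_\alpha\Big)\sum_{k=1}^N\theta_kA_k+\sum_\alpha\sigma_\alpha\Psi_\alpha\Big].
\]
The bracket equals $A_k$ in $B_k$, so $w^0=\xi_k$ there. In $\cG_\alpha$ we have $w^0=\xi_i+w_\alpha[\xi]$. In the rest of $\Omega_q\cap\cC_\alpha$, the thickness $H$ is bounded from below. Hence $w^0$ is locally Lipschitz in $(q,x)$ and belongs to $V(q)$.

Let $\cH=H$ in the gaps $\cG_\alpha$ and $\cH=1$ elsewhere. By \eqref{ptw} and \eqref{int},
\begin{equation}\label{w0}
|w^0|\leq C\cH^{-1/2},\qquad|\nabla w^0|+|\partial_qw^0|\leq C\cH^{-3/2},\qquad d\leq C\cH,\qquad\int_\Omega\cH^{-a}dx\leq C\ \text{ if }a<2 .
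\end{equation}

\medskip
\noindent{\bf The viscous term.} We write $\mathsf a(u,\phi)=2\int_\Omega D(u):D(\phi)\,dx$. For divergence-free fields of $H^1_0(\Omega)$, this equals $\int_\Omega\nabla u:\nabla\phi\,dx$. We claim that, if $\phi\in V(q)$ vanishes in all the bodies, then
\begin{equation}\label{orth}
|\mathsf a(w^0[\xi],\phi)|\leq C|\xi|\,\|\nabla\phi\|_2 .
\end{equation}
We may assume that $|\xi|\leq1$. Let $\vartheta_\alpha(y)$ be a smooth cut-off on $\cG_\alpha$, supported in $\{|y|<r\}$ and equal to $1$ for $|y|\leq r/2$. We extend it by zero to $\Omega_q$. Then $\nabla w^0-\sum_\alpha\vartheta_\alpha\nabla w_\alpha$ is bounded in $\Omega_q$. Since $\div\phi=0$, we get
\[
\mathsf a(w^0,\phi)=\sum_\alpha\int_{\cG_\alpha}\vartheta_\alpha(\nabla w_\alpha-p_\alpha I):\nabla\phi\,dx+O(\|\nabla\phi\|_2).
\]
We integrate by parts. There is no boundary term, and $H$ is bounded from below on the support of $\nabla\vartheta_\alpha$. By \eqref{ptw}, each integral is at most
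\[
C\int_{\cG_\alpha}H^{-3/2}|\phi|\,dx\leq C\,\|H^{-1/2}\|_{L^2(\cG_\alpha)}\,\|\phi/H\|_{L^2(\cG_\alpha)}\leq C\|\nabla\phi\|_2 .
\]
The last step uses Poincar\'e's inequality in the variable $z$. This proves \eqref{orth}.

Now let $u\in V(q)$ and $\phi=u-w^0[v]$. This field vanishes in the bodies. From $\|\nabla\phi\|_2^2=\mathsf a(u,\phi)-\mathsf a(w^0[v],\phi)$, together with \eqref{orth} and \eqref{korn}, we deduce
\[
\|\nabla\phi\|_2+\|\nabla w^0[v]\|_2\leq C\|\nabla u\|_2 .
\]
In $\cG_\alpha$ we have $D(w^0[v])=D(w_\alpha[v])$. We apply \eqref{resist} with $\xi=v/|v|$ and we use \eqref{korn} again:
\[
\frac{|G_\alpha\cdot v|^2}{h_\alpha}\leq C\|\nabla u\|_2^2+C|v|^2\ln\frac1{h_\alpha}\leq C\|\nabla u\|_2^2\ln\frac1{h_\alpha}.
\]
Since $h\ln^3(1/h)$ is bounded, \eqref{normal} follows. Finally, \eqref{orth} and \eqref{w0} give
\[
\mathsf a(u,w^0[\xi])=\mathsf a(w^0[v],w^0[\xi])+O(\|\nabla u\|_2)=\sum_\alpha2\int_{\cG_\alpha}D(w_\alpha[v]):D(w_\alpha[\xi])\,dx+O(\|\nabla u\|_2).
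\]
With \eqref{resist} and \eqref{normal}, this is \eqref{visc} with $w^0$ in place of $w$.

\medskip
\noindent{\bf The logarithmic cut-off.} Let $\Psi=\curl(-\Delta)^{-1}w^0$ on $\R^3$, so that $\curl\Psi=w^0$. By \eqref{w0}, $w^0$ is bounded in $L^{7/2}$ and $\partial_qw^0$ is bounded in $L^{6/5}$. The H\"older, Calder\'on--Zygmund and Hardy--Littlewood--Sobolev inequalities give, respectively,
\begin{equation}\label{Psi}
\|\Psi\|_\infty\leq C,\qquad\|\nabla\Psi\|_3\leq C,\qquad\|\partial_q\Psi\|_2\leq C .
\end{equation}
We take $\eta$ so small that each $d_k$ is smooth on $\{0<d_k<2\eta\}$, and we set
\[
\chi=1-\prod_{k=0}^N\Big(1-S\big(\eta\ln(\eta/d_k)\big)\Big),\qquad w=\curl(\chi\Psi)=\chi w^0+\nabla\chi\times\Psi ,
\]
with $\chi=1$ on the objects. The function $\chi$ is smooth in $(q,x)$, and
\begin{equation}\label{chi}
\chi=1\ \text{ if }d\leq\eta e^{-1/\eta},\qquad \chi=0\ \text{ if }d\geq\eta,\qquad d\,|\nabla\chi|+d^2|\nabla^2\chi|\leq C\eta .
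\end{equation}
So $w$ belongs to $V(q)$, equals $\xi_k$ in $B_k$, and is locally Lipschitz in $(q,x)$. The difference $w-w^0$ is supported in $\{d\geq\eta e^{-1/\eta}\}$. On this set $\cH^{-1}\leq C_\eta$, and \eqref{w0} and \eqref{Psi} imply
\[
\|w-w^0\|_{H^1(\Omega)}+\|\partial_q(w-w^0)\|_2\leq C_\eta .
\]
This proves \eqref{visc} and the bound on $\|w\|_2$.

\medskip
\noindent{\bf The inertial terms.} By Lemma \ref{hardy} and \eqref{w0},
\[
\int_{\Omega_q}|u|\,|\partial_qw^0|\,dx\leq C|v|\int_\Omega\cH^{-3/2}dx+C\int_{\Omega_q}e_u\,\cH^{-1/2}dx\leq C\|\nabla u\|_2 .
\]
With the bound on $\partial_q(w-w^0)$, this gives the first inequality in \eqref{inert}. For the second one we write
\[
|\nabla w|\leq C\varpi+C|\nabla\chi|\,|\nabla\Psi|,\qquad \varpi=\chi|\nabla w^0|+|\nabla\chi|\,|w^0|+|\nabla^2\chi|\,|\Psi| .
\]
By \eqref{w0}, \eqref{Psi} and \eqref{chi}, we have $d^2\varpi\leq C\sqrt\eta$ and $\|\varpi\|_1\leq C_\eta$. Lemma \ref{hardy} then yields
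\[
\int_{\Omega_q}|u|^2\varpi\,dx\leq C_\eta|v|^2+C\sqrt\eta\,\|\nabla u\|_2^2 .
\]
Using the same lemma for only one of the two factors $|u|$, we also get
\begin{align*}
\int_{\Omega_q}|u|^2|\nabla\chi|\,|\nabla\Psi|\,dx
&\leq C_\eta|v|\,\|u\|_2\|\nabla\Psi\|_2+C\eta\,\|u\|_6\,\|e_u\|_{L^2(\Omega_q)}\|\nabla\Psi\|_3\\
&\leq C\eta\|\nabla u\|_2^2+C_\eta|v|^2 .
\end{align*}
The proposition is proved.
\end{proof}

We can now prove Lemma \ref{lem_ode}. We omit the superscript $\eps$ on $u$, $q$, $v$ and $\mu_\alpha$. Inequality \eqref{ode2} follows from \eqref{normal} and \eqref{bounds}, since
\begin{equation}\label{sqrt}
\eps\int_s^t\|\nabla u\|_2\,d\tau\leq C\sqrt\eps .
\end{equation}
To prove \eqref{ode1}, we fix $\xi$ with $|\xi|\leq1$. As $\delta(q)$ is bounded from below on $[s,t]$, the field $\phi(\tau,x)=w(q(\tau),x)$ is Lipschitz, and it can be used in \eqref{weak}.

The bodies do not contribute to the transport term. Indeed, if $\omega_i$ is the angular velocity in $\xi$, then $\partial_t\phi+u\cdot\nabla\phi=\omega_i\times(u-\dot c_i)$ in $B_i$. Hence
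\[
\int_{B_i}u\cdot(\partial_t\phi+u\cdot\nabla\phi)\,dx=-|B_i|\,\dot c_i\cdot(\omega_i\times\dot c_i)=0 .
\]
After multiplication by $\eps$, the identity \eqref{weak} therefore reads
\begin{multline}\label{bal}
\big[M(q)v\cdot\xi\big]_s^t-\int_s^tF\cdot\xi\,d\tau+2\nu\eps\int_s^t\!\!\int_\Omega D(u):D(w)\,dx\,d\tau\\
=-\eps\Big[\int_{\Omega_q}u\cdot w\,dx\Big]_s^t+\eps\int_s^t\!\!\int_{\Omega_q}\big(u\cdot\partial_vw+g\cdot w\big)\,dx\,d\tau+\eps\int_s^t\!\!\int_{\Omega_q}u\cdot(u\cdot\nabla w)\,dx\,d\tau .
\end{multline}

We estimate the right-hand side with \eqref{bounds} and Proposition \ref{prop_test}. The first term is at most $C_\eta\sqrt\eps$. So is the second one, by \eqref{inert} and \eqref{sqrt}. By \eqref{inert}, the third one is at most $C\sqrt\eta+C_\eta\eps$.

On the left-hand side we use \eqref{visc} and \eqref{sqrt}. We note that
\[
\nu\eps\,\frac{G_\alpha\cdot v}{h_\alpha}=-\frac d{d\tau}\Big(\frac{\mu_\alpha}{k_\alpha}\Big).
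\]
Up to an error $C_\eta\sqrt\eps$, the viscous term thus equals
\[
\sum_\alpha\int_s^t\Big(-\frac d{d\tau}\Big(\frac{\mu_\alpha}{k_\alpha}\Big)k_\alpha G_\alpha\cdot\xi+\mu_\alpha\cB_\alpha(v,\xi)\Big)d\tau
=-\Big[\sum_\alpha\mu_\alpha G_\alpha\cdot\xi\Big]_s^t+\sum_\alpha\int_s^t\mu_\alpha\,\cA_\alpha(v,\xi)\,d\tau .
\]
We insert this in \eqref{bal} and we take the supremum over $|\xi|\leq1$. The left-hand side of \eqref{ode1} is then at most $C\sqrt\eta+C_\eta\sqrt\eps$. Since it does not depend on $\eta$, we obtain \eqref{ode1} with
\[
\kappa(\eps)=\inf_\eta\big(C\sqrt\eta+C_\eta\sqrt\eps\big),
\]
which tends to $0$ with $\eps$. Lemma \ref{lem_ode} is proved.

\begin{thebibliography}{99}

\bibitem{BHPS}
D.~Bonheure, M.~Hillairet, C.~Patriarca, and G.~Sperone.
\newblock Long-time behavior of an anisotropic rigid body interacting with a Poiseuille flow in an unbounded 2D channel.
\newblock arXiv:2406.01092, 2024.

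\bibitem{CB}
I.~L. Claeys and J.~F. Brady.
\newblock Lubrication singularities of the grand resistance tensor for two arbitrary particles.
\newblock {\em PhysicoChem. Hydrodyn.}, 11:261--293, 1989.

\bibitem{Cox}
R.~G. Cox.
\newblock The motion of suspended particles almost in contact.
\newblock {\em Int. J. Multiphase Flow}, 1:343--371, 1974.

\bibitem{DSH}
R.~H. Davis, J.-M. Serayssol, and E.~J. Hinch.
\newblock The elastohydrodynamic collision of two spheres.
\newblock {\em J. Fluid Mech.}, 163:479--497, 1986.

\bibitem{DE}
B.~Desjardins and M.~J. Esteban.
\newblock On weak solutions for fluid-rigid structure interaction: compressible and incompressible models.
\newblock {\em Comm. Partial Differential Equations}, 25:1399--1413, 2000.

\bibitem{Feireisl}
E.~Feireisl.
\newblock On the motion of rigid bodies in a viscous incompressible fluid.
\newblock {\em J. Evol. Equ.}, 3:419--441, 2003.

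\bibitem{GVH}
D.~G\'erard-Varet and M.~Hillairet.
\newblock Regularity issues in the problem of fluid structure interaction.
\newblock {\em Arch. Ration. Mech. Anal.}, 195:375--407, 2010.

\bibitem{GVHW}
D.~G\'erard-Varet, M.~Hillairet, and C.~Wang.
\newblock The influence of boundary conditions on the contact problem in a 3D Navier--Stokes flow.
\newblock {\em J. Math. Pures Appl.}, 103:1--38, 2015.

\bibitem{GSST}
G.~Gravina, S.~Schwarzacher, O.~Sou\v{c}ek, and K.~T\r{u}ma.
\newblock Contactless rebound of elastic bodies in a viscous incompressible fluid.
\newblock {\em J. Fluid Mech.}, 942:A34, 2022.

\bibitem{H07}
M.~Hillairet.
\newblock Lack of collision between solid bodies in a 2D incompressible viscous flow.
\newblock {\em Comm. Partial Differential Equations}, 32:1345--1371, 2007.

\bibitem{HK}
M.~Hillairet and T.~Kela\"{\i}.
\newblock Justification of lubrication approximation: an application to fluid/solid interactions.
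\newblock {\em Asymptot. Anal.}, 95:187--241, 2015.

\bibitem{HS}
M.~Hillairet and L.~Sabbagh.
\newblock Global solutions to coupled (Navier-)Stokes Newton systems in $\mathbb R^3$.
\newblock {\em Asymptot. Anal.}, 132, 2023.

\bibitem{HT09}
M.~Hillairet and T.~Takahashi.
\newblock Collisions in three-dimensional fluid structure interaction problems.
\newblock {\em SIAM J. Math. Anal.}, 40:2451--2477, 2009.

\bibitem{HT}
M.~Hillairet and T.~Takahashi.
\newblock Existence of contacts for the motion of a rigid body into a viscous incompressible fluid with the Tresca boundary conditions.
\newblock arXiv:1912.01882, 2019.

\bibitem{Hopf}
E.~Hopf.
\newblock Ein allgemeiner Endlichkeitssatz der Hydrodynamik.
\newblock {\em Math. Ann.}, 117:764--775, 1941.

\bibitem{Lefebvre}
A.~Lefebvre.
\newblock Numerical simulation of gluey particles.
\newblock {\em M2AN Math. Model. Numer. Anal.}, 43:53--80, 2009.

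\bibitem{Maury}
B.~Maury.
\newblock A gluey particle model.
\newblock {\em ESAIM Proc.}, 18:133--142, 2007.

\bibitem{Moreau}
J.~J. Moreau.
\newblock Unilateral contact and dry friction in finite freedom dynamics.
\newblock In {\em Nonsmooth Mechanics and Applications}, CISM Courses and Lectures 302, pages 1--82. Springer, 1988.

\bibitem{OS}
M.~E. O'Neill and K.~Stewartson.
\newblock On the slow motion of a sphere parallel to a nearby plane wall.
\newblock {\em J. Fluid Mech.}, 27:705--724, 1967.

\bibitem{Oschmann}
F.~Oschmann.
\newblock To collide, or not to collide, that is the question -- a survey.
\newblock arXiv:2408.00010, 2024.

\bibitem{PW}
C.~Perrin and M.~Westdickenberg.
\newblock One-dimensional granular system with memory effects.
\newblock {\em SIAM J. Math. Anal.}, 50:5921--5946, 2018.

\end{thebibliography}

\end{document}
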